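\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fM}{\mathfrak M}
\newcommand{\hK}{\mathrm{ht}}
\newcommand{\hF}{\mathrm{ht}_{F}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\MT}{\mathrm{MT}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\cyc}{\chi_{\mathrm{cyc}}}
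\newcommand{\dega}{\widehat{\deg}\,}

\title[Abelian motives and Kato heights]{Abelian motives, Kato heights\\ and the Mumford--Tate conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kato and Koshikawa have conjectured that, over a number field, there are only finitely many semistable integral motives with given Hodge numbers and bounded height. We study this conjecture, in every weight, for the motives that over $\Qb$ can be cut out of abelian varieties. We prove that it holds for them up to isogeny, with no condition on polarizations or on Mumford--Tate groups, and that in its full form it is equivalent to the Mumford--Tate conjecture. In particular it holds for the motives of K3 surfaces.

These results follow from a comparison theorem: the Kato height of such a motive is a positive combination of Faltings heights of abelian varieties of bounded dimension over a fixed number field, up to an error which is doubly logarithmic in the conductor.
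\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Faltings' proof of the Tate conjecture for abelian varieties \cite{Fal83} rests on two properties of his height: it varies little in an isogeny class, and only finitely many abelian varieties of given dimension over a given number field have bounded height. Kato \cite{Kat14,Kat18} has extended the Faltings height to pure motives equipped with an integral structure. Koshikawa \cite{Kos15} has given a variant of Kato's definition, which is the one used here, and has established the first property for it.

The second property is a conjecture (\cite[Conjecture 4.2]{Kat14}, \cite[Section 10]{Kos15}): \emph{over a given number field, the semistable integral motives with given Hodge numbers and bounded height fall into finitely many isomorphism classes.} We shall call it \emph{Kato's conjecture}.

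\subsection{}
Beyond weight one, the evidence for this conjecture that we know of concerns motives that vary in a fixed algebraic family, or in a fixed isogeny class. Koshikawa proves finiteness in certain families over curves and over projective bases. Lin \cite{Lin25} studies the heights in a geometric isogeny class, assuming the adelic Mumford--Tate conjecture.

Over function fields, the counterpart of the Kato height is the degree of the Griffiths line bundle. Mordant \cite{Mor25} has proposed to approach its Northcott property by comparing it with a height for which this property holds by construction, namely the GIT height of pencils of hypersurfaces. His questions have been answered by Park \cite{Par26}, and the Griffiths line bundle is now known to be ample on a compactification of each period image \cite{BFMT25}.

Kato's conjecture is not a statement about one family. For instance, motives with the Hodge numbers of a K3 surface lie on infinitely many Shimura varieties, attached to quadratic lattices of arbitrarily large discriminant. Comparing the Kato height with a Weil height on each of them gives no finiteness statement, unless the constants are controlled.

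\subsection{}
In this paper we follow the comparison strategy over number fields, for a whole Tannakian category. A motive over a number field $K$ is called \emph{abelian} if, over $\Qb$, it belongs to the Tannakian category generated by abelian varieties. Morphisms between such motives are given by absolute Hodge classes. We denote by $\cS(K,n,w)$ the class of semistable abelian motives over $K$ which have rank $n$, are pure of weight $w$, and have Hodge types $(r,w-r)$ with $0\le r\le w$. The last condition can always be achieved by a Tate twist, which does not change the height. An \emph{integral motive} is a pair $(M,T)$, where $T$ is a Galois-stable lattice. Its height is denoted by $\hK(M,T)$, and its \emph{isogeny class} is the isomorphism class of $M$. See Section \ref{sec:def} for the definitions.

\begin{theorem}\label{thm:isog}
For every real number $c$, the integral motives $(M,T)$ with $M\in\cS(K,n,w)$ and $\hK(M,T)\le c$ fall into finitely many isogeny classes.
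\end{theorem}

We also determine what separates this statement from Kato's conjecture.

\begin{theorem}\label{thm:MT}
\begin{enumerate}
\item The integral motives of Theorem \ref{thm:isog} that satisfy the Mumford--Tate conjecture fall into finitely many isomorphism classes.
\item Kato's conjecture holds for abelian motives over all number fields if and only if the Mumford--Tate conjecture holds for all abelian varieties over number fields.
\end{enumerate}
\end{theorem}

The ``only if'' part of (2) is Tate's argument \cite{Tat66}, which was Kato's motivation. The new assertions are (1) and the ``if'' part. Here is an unconditional instance, in which neither the dimension nor the degree of a polarization is fixed.

\begin{corollary}\label{cor:K3}
Fix $K$, $c$ and an integer $b\geq4$. Let $X$ range over the K3 surfaces and projective hyperk\"ahler varieties over $K$ with $b_2(X)=b$, such that $H^2(X)$ is semistable of height at most $c$. Then the integral motives $H^2(X)$ fall into finitely many isomorphism classes. So do the K3 surfaces among these $X$.
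\end{corollary}

\subsection{}
These theorems are consequences of the following comparison with the stable Faltings height $\hF$. We denote by $N(M)$ the product of the prime numbers below the places of bad reduction of $M$.

\begin{theorem}\label{thm:comp}
There exist a number field $L\supset K$ and a constant $C\geq 1$, depending only on $(K,n,w)$, with the following property. For every $M\in\cS(K,n,w)$, there are semistable abelian varieties $(A_i)_{i\in I}$ over $L$, with $\sum_i\dim A_i\le C$, and rational numbers $c_i\in[C^{-1},C]$, such that for every lattice $T$ of $M$:
\begin{equation}\label{eq:comp}
\Big|\hK(M,T)-\sum_{i\in I}c_i\,\hF(A_i)\Big|\le C\log\log(3N(M)).
\end{equation}
Moreover the following inequality holds:
\begin{equation}\label{eq:cond}
\hK(M,T)\geq C^{-1}\log N(M)-C.
\end{equation}
\end{theorem}

The set $I$ indexes the absolutely simple factors of the adjoint Mumford--Tate group of $M$, and the $c_i$ are essentially ratios of Dynkin indices; see \eqref{eq:ci}. The point is that $L$ and $C$ do not depend on this group, nor on the position of $T$ with respect to it.

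\subsection{}
The proof has three steps, each of which starts from a known construction.

The abelian varieties $A_i$ are Kuga--Satake varieties in a generalized sense. Over $\C$ they go back to Satake and Deligne \cite[1.3, 2.3]{Del79}. Their descent to a number field is a lifting problem of the kind studied by Tate and by Patrikis \cite{Pat19}. We show that semistability allows one to solve all these problems over a single field $L$.

Next we bound the variation of the height in an isogeny class. The method is that of Faltings and Raynaud \cite{Fal83,Szp85}, extended to motives by Koshikawa. We need a bound which is uniform in $M$, and we prove it in full.

This bound lets us replace $T$ by a better lattice. After a bounded extension of the coefficients, there is one which is preserved by a Chevalley lattice of the Mumford--Tate Lie algebra. For such lattices we show that the height depends on the representation only through its trace form, up to a bounded term. This is an arithmetic version of the proportionality between the Griffiths line bundles of the various representations of a group, for which we refer to Goldring \cite{Gol19}.

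\subsection{}
Our methods do not reach motives that are not abelian, and so they say nothing about general hypersurfaces of dimension at least two and large degree. For arbitrary motives, Kato's conjecture remains open even up to isogeny.

\subsection{}
Section \ref{sec:def} contains the definitions. In Section \ref{sec:comp} we state the three steps above and derive Theorem \ref{thm:comp} from them, and in Section \ref{sec:fin} we prove the finiteness theorems. The second half of the paper contains the remaining proofs. Section \ref{sec:local} is devoted to $p$-adic Hodge theory, and Sections \ref{sec:lift}, \ref{sec:isog} and \ref{sec:dynkin} carry out the three steps.

A quantity is called \emph{bounded}, or $O(1)$, when it is bounded in terms of $(K,n,w)$. The constants implied by $O(\cdot)$ have the same dependence.

\section{The Kato height of an abelian motive}\label{sec:def}

\subsection{Abelian motives}

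\subsubsection{}
Number fields are subfields of $\Qb\subset\C$, and $\Gamma_k$ is the absolute Galois group of a field $k$. We use Andr\'e's category of motives \cite{And96a}. A motive $M$ over $K$ has realizations $M_B$, $M_p$ and $M_\dR$, related by the complex and $p$-adic comparison isomorphisms.

Hodge classes on abelian varieties are absolute Hodge \cite[I]{DMOS82} and motivated \cite[Th\'eor\`eme 0.6.2]{And96a}. Hence abelian motives over $\Qb$ embed fully faithfully into rational Hodge structures. The Tannakian group $\cG_K$ of the abelian motives over $K$ is an extension:
$$1\longrightarrow\cG\longrightarrow\cG_K\longrightarrow\Gamma_K\longrightarrow1,$$
and the $p$-adic realizations are given by sections $\Gamma_K\to\cG_K(\Q_p)$ \cite[II.6]{DMOS82}. The group $\cG$ is connected, and its image in $GL(M_B)$ is the Mumford--Tate group $\MT(M)$. We say that $M$ \emph{satisfies the Mumford--Tate conjecture} if, for every $p$, the Zariski closure of the image of $\Gamma_K$ in $GL(M_p)$ contains $\MT(M)_{\Q_p}$.

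An \emph{$E$-motive}, for a number field $E$, is a representation of $\cG_{K,E}$, or equivalently a motive with an action of $E$.

\subsubsection{}
A \emph{lattice} of $M$ is a lattice $T\subset M_B$ such that $T_p:=T\otimes\Z_p$ is $\Gamma_K$-stable for every $p$. The motive $M$ is \emph{semistable} if every $M_p$ is semistable at every finite place $v$; for $v\nmid p$ this means that inertia acts unipotently. It has \emph{bad reduction} at $v$ if inertia at $v$ acts non-trivially on some $M_p$ with $v\nmid p$.

\subsection{The Hodge lattices}\label{ss:hodge}

Let $k$ be a finite extension of $\Q_p$, and $T$ a stable lattice in a semistable representation $V$ of $\Gamma_k$. Put $D=(V\otimes B_\dR)^{\Gamma_k}$, and assume that the jumps of its filtration $F^\bullet$ lie in $[0,w]$. Fix a uniformizer of $k$, with Eisenstein polynomial $\mathcal E$, and let $\Gamma_\infty\subset\Gamma_k$ be the stabilizer of a compatible system of its $p$-power roots.

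Kisin \cite{Kis06} attaches to $T$ a module $\fM$, which only depends on $T_{|\Gamma_\infty}$, and whose formation commutes with tensor products. The quotient $D_0=\varphi^*\fM/\mathcal E\varphi^*\fM$ is a lattice in $D$, and $\varphi^*\fM\cap\mathcal E^r\fM$ maps onto a lattice in $F^rD$. We denote its image in $\gr^rD$ by $\cH^r(T)$, and put $\cH(T)=\bigoplus_r\cH^r(T)$. The definition extends to arbitrary jumps by Tate twists.

We shall use the following description (see \cite{Liu10}, \cite[Section 4]{Liu18}, \cite[Section 4]{BMS18}). Let $\xi$ generate the kernel of $\Ainf\to\cO_{\C_p}$. The base change $\mathbb M$ of $\varphi^*\fM$ to $\Ainf$ is a $\Gamma_k$-stable submodule of $T\otimes\Ainf$, with
$$\mathbb M\otimes B_\dR^+=D\otimes_kB_\dR^+\quad\text{and}\quad\mathbb M/\xi\mathbb M=D_0\otimes\cO_{\C_p}.$$
The lattice $\cH^r(T)\otimes\cO_{\C_p}$ is the image of $\mathbb M\cap\xi^r(V\otimes B_\dR^+)$ in $\gr^rD\otimes\C_p$.

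\subsection{The height}

\subsubsection{}
Let $(M,T)$ be a semistable integral abelian motive of weight $w$ over $K$. Consider the $K$-line:
$$\mathcal K(M)=\bigotimes_r(\det\gr^rM_\dR)^{\otimes(2r-w)}.$$
At a place above $p$, it is metrized by the lattices $\cH^r(T_p)$. At an archimedean place, choose Hermitian metrics on the spaces $H^{r,w-r}$ for which the complex conjugations $H^{r,w-r}\to H^{w-r,r}$ are isometries. The induced metric on $\mathcal K(M)$ does not depend on this choice, nor on $T$. The \emph{Kato height} is:\footnote{Koshikawa defines the filtration over Breuil's ring. This enlarges $\cH^r(T)$ at most to $(w!)^{-1}\cH^r(T)$. One may also use the exponents $r$ in place of $r-w/2$. By Lemmas \ref{lem:HT} and \ref{lem:FL}, these variants change the height by $O(1)$ on $\cS(K,n,w)$.}
$$\hK(M,T)=\frac{\dega\mathcal K(M)}{2[K:\Q]}.$$
It is additive in direct sums, and invariant under Tate twists and extensions of $K$. For a semistable abelian variety $A$ over $K$, the difference $\hK(H^1(A),H^1(A(\C),\Z))-\hF(A)$ is bounded in terms of $K$ and $\dim A$. We refer to \cite{Kat14,Kos15} for these facts.

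\subsubsection{}\label{ss:faltings}
We shall use two properties of the semistable abelian varieties $A$ of given dimension over a given number field.

First, those of bounded Faltings height fall into finitely many isomorphism classes. This is Faltings' theorem combined with Zarhin's trick \cite{Fal83,Szp85}.

Second, there is a constant $a>0$, depending only on the dimension and the field, such that $\hF(A)\geq a^{-1}\log N(H^1(A))-a$; see \cite[Theorem 1.1]{Paz}.

\section{Comparing the Kato height with Faltings heights}\label{sec:comp}

\subsection{Three propositions}

Let $M\in\cS(K,n,w)$ and $G=\MT(M)$. If $E$ is a number field that splits $G$, we write the derived algebra of $\mathrm{Lie}\,G_E$ as a sum of simple ideals:
$$\fg=\bigoplus_{i\in I}\fg_i.$$
For a $\fg$-module $X$, the restriction to $\fg_i$ of the trace form of $X$ is $\kappa_i(X)$ times the Killing form. The number $\kappa_i(X)$ is rational, and positive unless $\fg_i$ acts trivially.

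\begin{proposition}\label{prop:lift}
There exist a totally imaginary Galois number field $L\supset K$, a CM abelian variety $B_0$ over $L$ with good reduction everywhere, and a finite set $\Delta$ of $L$-motives of rank one over $L$, given by characters of $\MT(B_0)_L$, which depend only on $(K,n,w)$ and have the following properties.
\begin{enumerate}
\item For $M,M'\in\cS(K,n,w)$, the group $\cG_L$ acts on $M\oplus M'$ through $\MT(M\oplus M')$.
\end{enumerate}
Let $M\in\cS(K,n,w)$, and let $E\supset L$ be a number field that splits $G$. By {\rm(1)}, the $\fg_i$ and the irreducible $G_E$-submodules $U$ of $M_B\otimes E$ are $E$-motives over $L$.
\begin{enumerate}
\setcounter{enumi}{1}
\item For each $i\in I$, there is a semistable abelian variety $A_i$ over $L$, with an action of $E$ up to isogeny, such that $V_i:=H^1(A_i)$ has bounded rank over $E$. There is a morphism of $E$-motives $\fg_i\otimes_EV_i\to V_i$ which makes $V_i$ a non-trivial absolutely irreducible $\fg_i$-module.
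\item Each of the $E$-motives $\det_EU$ and $\det_EV_i$ is isomorphic to $\delta\otimes_LE$ for some $\delta\in\Delta$.
\end{enumerate}
\end{proposition}

Observe that $\fg_i$ is a submotive of $\End_E(V_i)$, and that by Schur's lemma the projective action of $\cG_L$ on $V_i$ factors through $G^\ad$. Consequently the abelian variety
\begin{equation}\label{eq:B}
B:=B_0\times\prod_{i\in I}A_i
\end{equation}
satisfies $\MT(B)^\ad=G^\ad$, as quotients of $\cG$. Since unipotent elements are detected in the adjoint group, $B$ and $M$ have the same places of bad reduction over $L$.

\begin{proposition}\label{prop:isog}
For $M\in\cS(K,n,w)$ and any two lattices $T$ and $T'$ of $M$, we have:
$$\hK(M,T)-\hK(M,T')=O\big(\log\log(3N(M))\big).$$
\end{proposition}

The height of an $E$-motive is understood to be that of the underlying motive.

\begin{proposition}\label{prop:dynkin}
In Proposition \ref{prop:lift}, one can choose $E$ of bounded degree, and lattices $T_U$ and $T_{V_i}$ of the motives $U$ and $V_i$ over $L$, in such a way that:
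$$\hK(U,T_U)=\sum_{i\in I}\frac{\kappa_i(U)}{\kappa_i(V_i)}\,\hK(V_i,T_{V_i})+O(1).$$
\end{proposition}

These propositions are proved in Sections \ref{sec:lift}, \ref{sec:isog} and \ref{sec:dynkin}.

\subsection{Proof of Theorem \ref{thm:comp}}

Choose $E$ and the lattices as in Proposition \ref{prop:dynkin}, and replace $A_i$ by the isogenous abelian variety defined by $T_{V_i}$. Decompose $M_L\otimes E$ into irreducible summands $U$. As a motive, it is a sum of $[E:\Q]$ copies of $M_L$. Proposition \ref{prop:isog}, for the triple $(L,n[E:\Q],w)$, applies to its two lattices $T\otimes\cO_E$ and $\bigoplus_UT_U$, and gives:
$$[E:\Q]\,\hK(M,T)=\sum_U\hK(U,T_U)+O\big(\log\log(3N(M))\big).$$
Together with Proposition \ref{prop:dynkin}, this proves \eqref{eq:comp} with
\begin{equation}\label{eq:ci}
c_i=\frac{\kappa_i(M_B\otimes E)}{[E:\Q]\,\kappa_i(V_i)}.
\end{equation}
These numbers are positive, and lie in a finite set because all the dimensions are bounded.

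Put $H=\sum_i\max(1,\hF(A_i))$. By \ref{ss:faltings}, the $\hF(A_i)$ are bounded below, and $\log N(M)=O(H)$. The error term in \eqref{eq:comp} is therefore $O(\log(2+H))$. After increasing $C$, we obtain:
\begin{equation}\label{eq:H}
\hK(M,T)\geq C^{-1}H-C.
\end{equation}
This implies \eqref{eq:cond}. \qed

\section{The finiteness theorems}\label{sec:fin}

\subsection{Proof of Theorem \ref{thm:isog}}

Assume that $\hK(M,T)\le c$. By \eqref{eq:H} and \ref{ss:faltings}, the abelian variety $B$ lies in a finite set, and so does the quotient $G^\ad$ of $\cG$.

Let $U$ be an irreducible constituent of the representation $M_B\otimes\Qb$ of $\cG_{\Qb}$. Its projectivization is a projective representation of $G^\ad$ of dimension at most $n$, and its determinant belongs to $\Delta$. Both lie in finite sets, and they determine $U$ because $\cG$ is connected. Thus there are finitely many possibilities for the motive $M_{\Qb}$.

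If $M,M'\in\cS(K,n,w)$ become isomorphic over $\Qb$, they are isomorphic over $L$ by Proposition \ref{prop:lift}(1). Then $M'$ is a direct summand of the motive induced from $M_L$, which leaves finitely many possibilities by semisimplicity. \qed

\subsection{Proof of Theorem \ref{thm:MT}}

\subsubsection{}
To prove (1), it remains to show that a fixed $M$ satisfying the Mumford--Tate conjecture has finitely many lattices up to automorphisms. We adapt Faltings' argument for abelian varieties. The constants in this paragraph may depend on $M$.

The identity component of the $p$-adic monodromy group of $B$ maps onto $\MT(B)^\ad=G^\ad$ by assumption. It maps onto the abelianization of $\MT(B)$ by the theory of complex multiplication. Hence $B$ satisfies the Mumford--Tate conjecture. By \cite[Theorem A]{CM20}, this implies that the image of $\Gamma_L$ in $\MT(B)(\Z_p)$ has index bounded independently of $p$.

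The quotient of $G$ by the finite central subgroup on which all the characters $\det U$ are trivial is also a quotient of $\MT(B)$. Fix a lattice $T$ of $M$. By Lang's theorem, it follows that for some $\epsilon>0$ and all large $p$, the image of $\Gamma_L$ in $GL(T/pT)$ has at least $\epsilon p^{\dim G}$ elements.

Let $G'$ be the image of $\cG_K$ in $GL(M_B)$. Let $\mathcal A\subset\End(M_B)$ be the semisimple algebra that it spans, and let $R=\mathcal A\cap\End(T)$. Denote by $R'_p$ the $\Z_p$-span of the image of $\Gamma_K$. This image is Zariski dense in $G'$, so $R'_p$ has finite index in $R\otimes\Z_p$.

For large $p$, a non-zero linear form on $R/pR$ is not identically zero on some component of $G'_{\F_p}$, and has $O(p^{\dim G-1})$ rational zeros there. That component contains at least $\epsilon p^{\dim G}$ elements of the Galois image. Hence $R'_p=R\otimes\Z_p$ for large $p$.

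The $R'_p$ are thus the completions of an order $R'$ of $\mathcal A$. The lattices of $M$ are the $R'$-stable lattices in $M_B$, and $\End(M)$ is the commutant of $R'$. The Jordan--Zassenhaus theorem concludes the proof of (1). The ``if'' part of (2) follows, since the Mumford--Tate conjecture for an abelian variety implies it for every motive in the category that it generates.

\subsubsection{}
Conversely, assume Kato's conjecture for abelian motives. Let $A$ be an abelian variety over a number field $K$. After enlarging $K$, it is semistable and its $p$-adic monodromy group is contained in $\MT(A)_{\Q_p}$. This group is reductive \cite{Fal83}, so it is determined by its tensor invariants \cite[I.3.1]{DMOS82}, which all have weight zero. It suffices to show that a $\Gamma_K$-invariant vector $x$ in the $p$-adic realization of $P=\End(H^1(A))^{\otimes a}$ is invariant under $\MT(A)$.

Let $M=P\oplus\mathbf 1$, and choose a lattice $T$ such that $T_p$ contains $(x,1)$. Let $T(m)$ be the lattice equal to $\Z_p(x,1)+p^mT_p$ at $p$, and to $T$ elsewhere. By Proposition \ref{prop:isog} the heights of the $(M,T(m))$ are bounded independently of $m$. So for some $m_0$ and infinitely many $m$, there is an automorphism $u_m$ of $M$ with $u_mT(m_0)=T(m)$.

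A limit point $u$ of the $u_m$ in the compact ring $\End(M,T(m_0))\otimes\Z_p$ has image $\Q_p(x,1)$ in $M_p$. This line is therefore stable under $\MT(A)$, and $x$ is invariant. \qed

\subsection{Proof of Corollary \ref{cor:K3}}

The motive $H^2(X)$ is abelian and satisfies the Mumford--Tate conjecture \cite[Theorems 1.5.1 and 1.6.1]{And96b}, so Theorem \ref{thm:MT}(1) applies. By \eqref{eq:cond}, its places of bad reduction lie in a fixed finite set. According to \cite{Tak20}, only finitely many K3 surfaces over $K$ have $\ell$-adic cohomology unramified outside a given finite set of places. \qed

\section{Hodge lattices at small and at large primes}\label{sec:local}

We keep the notation of \ref{ss:hodge}, and denote the cyclotomic character by $\cyc$.

\subsection{Comparison with the Hodge--Tate decomposition}

A generator of $\Z_p(1)$ turns the Hodge--Tate decomposition into an isomorphism
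$$\theta:\gr D\otimes_k\C_p\xrightarrow{\ \sim\ }V\otimes\C_p,$$
compatible with tensor products. The group $\Gamma_k$ acts on $\theta(\gr^rD)$ by $\cyc^{-r}$.

\begin{lemma}\label{lem:HT}
There is an integer $c$, depending only on $k$, $w$ and the rank of $T$, such that $p^c\,\gr D_0\subset\cH(T)\subset\gr D_0$ and
$$p^c\,T\otimes\cO_{\C_p}\subset\theta(\cH(T)\otimes\cO_{\C_p})\subset p^{-c}\,T\otimes\cO_{\C_p}.$$
\end{lemma}

\begin{proof}
For $j\neq0$, Tate \cite[Section 3]{Tat67} shows that $\C_p(j)$ has no invariants, and that the group $H^1(\Gamma_k,\cdot)$ of a lattice in $\C_p(j)$ is killed by a power of $p$. The graded pieces of $\mathbb M/\xi^{w+1}\mathbb M$ are the modules $D_0\otimes(\xi^j)/(\xi^{j+1})$. So, for a suitable $c$ and every $x\in D_0$, the element $p^cx$ lifts to an invariant of $\mathbb M/\xi^{w+1}\mathbb M$. By uniqueness, this invariant is the class of $p^cx\otimes1$. In other words, there is $\tilde x\in\mathbb M$ with:
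$$\tilde x\equiv p^cx\otimes1\pmod{\xi^{w+1}D\otimes B_\dR^+}.$$
Suppose $x\in D_0\cap F^rD$, with $r\le w$. Then $\tilde x$ lies in $\xi^r(V\otimes B_\dR^+)$, so the class of $p^cx$ lies in $\cH^r(T)$. This proves the first assertion. Moreover $\tilde x\in\xi^r(T\otimes\Ainf)$, and reducing modulo $\xi^{r+1}$ gives $\theta(x)\in p^{-c}T\otimes\cO_{\C_p}$, after increasing $c$.

Thus the matrix of $\theta$, in bases of $\gr D_0$ and of $T$, has entries in $p^{-c}\cO_{\C_p}$. Its determinant is the corresponding matrix for $\det T$, which is an unramified twist of some $\Z_p(-d)$, so it is a unit. Cramer's rule bounds the inverse matrix.
\end{proof}

\subsection{Reduction to Fontaine--Laffaille theory}

At large primes we need exact statements, including at the places of bad reduction. They are available because the monodromy operator $\mathsf N$ of an abelian motive satisfies:
\begin{equation}\label{eq:transv}
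\mathsf N\,F^rD\subset F^{r-1}D\quad\text{for all }r.
\end{equation}
Indeed this is trivial for $H^1$ of an abelian variety, it is preserved by tensor operations and direct summands, and it may be checked over a finite extension of $k$.

\begin{lemma}\label{lem:FL}
Assume that $p>2$ and that $k$ is unramified over $\Q_p$. Consider the lattices in semistable representations that satisfy \eqref{eq:transv} and have jumps in $[0,p-2]$.
\begin{enumerate}
\item The functor $\cH$ extends to an exact functor on the subquotients of these lattices. It preserves lengths, and it commutes with tensor products whose jumps remain in $[0,p-2]$.
\item If a subquotient is free of rank one over $\Z/p^m$, and its image by $\cH$ lies in degree $d$, then inertia acts on it by $\cyc^{-d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $D'$ be the filtered $\varphi$-module $D$, with $\mathsf N$ replaced by $0$. In \cite[1.2]{Kis06}, Kisin attaches to $D$ a $\varphi$-module over the open unit disc. It is a modification of the constant module $D$ at the chosen roots $\pi_m$ of the uniformizer. The lattice that prescribes the modification at $\pi_m$ is the image of the one for $D'$ under $\exp(a\log(u/\pi_m)\mathsf N)$, where $u$ is the coordinate and $a$ is a scalar. Since $\log(u/\pi_m)$ vanishes at $\pi_m$, condition \eqref{eq:transv} shows that the two lattices coincide.

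So $D$ and $D'$ define the same $\varphi$-module. By \cite[1.3.8 and 2.1.5]{Kis06}, $D'$ is weakly admissible, and the associated crystalline representation $V'$ satisfies $V'_{|\Gamma_\infty}=V_{|\Gamma_\infty}$. This identification is compatible with morphisms and tensor products.

On torsion crystalline representations with jumps in $[0,p-2]$, restriction to $\Gamma_\infty$ is fully faithful \cite{Bre99,Oze14}. It preserves simple objects, because these are tame and $\Gamma_\infty$ surjects onto the tame quotient of $\Gamma_k$. A simple $\Gamma_\infty$-submodule of such a representation is therefore isomorphic to one of its Jordan--H\"older factors, and is $\Gamma_k$-stable by full faithfulness. By induction on the length, every $\Gamma_\infty$-submodule is $\Gamma_k$-stable. Hence every stable lattice $T$ of $V$ is also a stable lattice of $V'$, with the same module $\fM$.

For a lattice of $V'$, the filtered lattice $D_0$ is its Fontaine--Laffaille module, and $\cH(T)=\gr D_0$ (\cite[Proposition 4.1.2]{Liu18}, \cite[Section 2]{Kos15}). Now (1) follows from the exactness of the Fontaine--Laffaille functor and the strictness of morphisms \cite{FL82}. The same theory gives (2) for the action coming from $V'$. The characters defined by $V$ and $V'$ agree on $\Gamma_\infty$, which surjects onto $\Gamma_k^{\mathrm{ab}}$ since $\mu_p\not\subset k$. So they are equal.
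\end{proof}

\subsection{Characters of approximate weight zero}

At small primes, the following lemma replaces Lemma \ref{lem:FL}(2).

\begin{lemma}\label{lem:char}
Let $\psi:\Gal(\Q_p(\mu_{p^\infty})/\Q_p)\to(\Z/p^m)^\times$ be a character. Assume that there is $y\in\C_p^\times$ with $\gamma(y)/y\equiv\psi(\gamma)$ modulo $p^m\cO_{\C_p}$ for all $\gamma\in\Gamma_{\Q_p}$. Then the order of $\psi$ is bounded in terms of $p$.
\end{lemma}

\begin{proof}
All constants depend only on $p$, and we may assume that $m$ is large. Let $k_1=\Q_p(\mu_{2p})$, and let $\gamma$ generate $\Gal(\Q_p(\mu_{p^\infty})/k_1)$. By \cite[Proposition 7]{Tat67}, the completion of $\Q_p(\mu_{p^\infty})$ is a topological direct sum $k_1\oplus Y$, where $\gamma-1$ has a continuous inverse on $Y$.

Let $z\in\Z_p$ lift $\psi(\gamma)$. After raising $y$ and $\psi$ to a fixed power, $z$ is so close to $1$ that $(\gamma-z)^{-1}$ exists on $Y$, with the same norm as $(\gamma-1)^{-1}$. By Ax's theorem \cite{Ax70}, after decreasing $m$ by a constant, we may assume that $y=y_0+y_1\in k_1\oplus Y$. Both components of $(\gamma-z)y$ have norm $O(p^{-m}|y|)$. The second one shows that $|y_1|=O(p^{-m}|y|)$, so that $|y_0|=|y|$. The first one then shows that $|1-z|=O(p^{-m})$.
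\end{proof}

\section{Kuga--Satake varieties over a fixed number field}\label{sec:lift}

In this section we prove Proposition \ref{prop:lift}. We construct number fields $K\subset K_0\subset K_1\subset K_2\subset L$, which only depend on $(K,n,w)$.

\subsection{Connectedness and determinants}

\subsubsection{}
Let $(P,T)$ be a semistable integral abelian motive of rank at most $2n$. The group of components of the image of $\cG_K$ in $GL(P_B)$ is a quotient $\pi:\Gamma_K\to\Pi$, and $\pi$ factors through the action on $P_p$ for every $p$.

The kernel of the action on $T/pT$ has pro-$p$ image in $GL(P_p)$. So the kernel of the action on $T/6T$ is mapped by $\pi$ to a group which is both a $2$-group and a $3$-group. Hence the order of $\Pi$ is bounded. Moreover $\pi$ is unramified at every finite place, since unipotent elements lie in the identity component.

By the Hermite--Minkowski theorem, all these homomorphisms $\pi$ are trivial over one field $K_0$. We take it Galois over $\Q$ and containing $\sqrt{-1}$. This proves (1).

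\subsubsection{}
Let $\mu$ be the conjugacy class of the Hodge cocharacter, acting by $z^r$ on $H^{r,w-r}$. The group $\Gamma_\Q$ acts on conjugacy classes of cocharacters. Since $\cG_{K_0}$ acts on $M$ through $G$, the de Rham realization defines a $G$-torsor over $K_0$, with a filtration of type $\mu$. So the class $\tau\mu$ in $G$ depends only on the image of $\tau$ in $\Gal(K_0/\Q)$.

Recall that the abelianization of $\cG$ is the Serre group \cite[III, IV]{DMOS82}. Its characters $\delta$ correspond bijectively, by $s(\tau)=\langle\delta,\tau\mu\rangle$, to the locally constant functions $s:\Gamma_\Q\to\Z$ such that $s(\tau)+s(c\tau)$ is independent of $\tau$ and of the complex conjugation $c$. This constant is the weight of $\delta$.

Let $d_0$ bound the dimensions of the fundamental representations of the simple Lie algebras of rank at most $n$. Let $\Delta$ be the finite set of characters for which $s$ factors through $\Gal(K_0/\Q)$ and has values in $[0,\max(nw,d_0)]$. Choose a CM abelian variety $B_0$ such that they are all characters of $\MT(B_0)$.

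Choose $K_1\supset K_0$ which splits $\MT(B_0)$ and contains the roots of unity of order at most $d_0$. We also require that $B_0$ is defined over $K_1$ with good reduction everywhere, and that $\cG_{K_1}$ acts on $H^1(B_0)$ through $\MT(B_0)$. The elements of $\Delta$ are then characters of $\cG_{K_1}$, defined over $K_1$.

The restriction of $\det_EU$ to $\cG$ is some $\delta\in\Delta$. On $\cG_{K_1}$, the two characters differ by a character of finite order of $\Gamma_{K_1}$. It is unramified, by semistability, so it is trivial over the Hilbert class field of $K_1$. The field $L$ will contain this field, and (3) follows for $U$.

\subsection{Construction over $\Qb$}

\subsubsection{}
Fix $i\in I$. Choose an abelian variety $A'$ over $\Qb$ such that $M_{\Qb}$ lies in the category generated by $H^1(A')$. Then $\fg_i\otimes\Qb$ is a simple ideal of $\mathrm{Lie}\,\MT(A')_{\Qb}$. Some irreducible constituent of $H^1(A')\otimes\Qb$ has the form $V\otimes V'$, where $V$ is a non-trivial irreducible $\fg_i$-module and $V'$ is a module over the complementary ideal.

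Each $\tau\mu$ has weights in $\{0,1\}$ on $V\otimes V'$. So its component in $\fg_i$ either vanishes, or has exactly two eigenvalues on $V$, which differ by $1$. The second case occurs for some $\tau$, since the $\tau\mu$ generate $\MT(A')$. The difference between the extreme eigenvalues is then additive in the highest weight, and at least $1$ for each fundamental weight. So $V$ is fundamental, and $d:=\dim V\le d_0$. As $\fg_i$ is split, we may regard $V$ as an $E$-vector space.

In the second case, let $s(\tau)$ be the multiplicity of the larger eigenvalue. In the first case, let $s(\tau)$ be $d$ if $\tau$ fixes $\sqrt{-1}$, and $0$ otherwise. The group $G^\ad_{\mathbb R}$ is an inner form of its compact form. So complex conjugation acts on the Dynkin diagram by the opposition involution, which is central; hence every complex conjugation $c\in\Gamma_\Q$ acts in this way. It follows that $s(\tau)+s(c\tau)=d$, and $s$ defines a character $\delta\in\Delta$ of weight $d$.

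The projective action of $G_E$ on $V$ and the character $\delta$ define a homomorphism:
$$\bar\rho:\cG_{K_1,E}\longrightarrow PGL(V)\times\mathbb G_m=GL(V)/\mu_d.$$

\subsubsection{}
By the choice of $s$, each $\bar\rho\circ\tau\mu$ lifts to a cocharacter of $GL(V)$ with weights in $\{0,1\}$, and the weight cocharacter lifts to the homotheties. Lifts of tori along an isogeny are unique. We obtain an $E$-linear rational Hodge structure on $V$, of type $\{(1,0),(0,1)\}$. Its $d$-th tensor power over $E$ is the Betti realization of the $E$-motive $P$ defined by $\bar\rho$.

The Mumford--Tate group of $V$ is isogenous to that of $P$. Deligne's criterion for polarizability \cite[1.1.18]{Del79} is invariant under isogenies, so $V=H^1(A)$ for a complex abelian variety $A$.

The isomorphism $H^1(A)^{\otimes_Ed}\simeq P_\C$ is absolute Hodge. Thus, for every $\alpha\in\mathrm{Aut}(\C/\Qb)$, the Hodge structure $H^1({}^\alpha\!A)^{\otimes_Ed}$ is isomorphic to $P_B$. Only countably many Hodge structures on $V$ have this property. So $A$ has countably many conjugates, and descends to $\Qb$. It provides a lift
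$$\rho_0:\cG_E\longrightarrow GL(V)$$
of the restriction of $\bar\rho$ to $\cG_E$.

\subsection{Descent}

\subsubsection{}
We first extend the coefficients to $\Qb$. The pull-back of $GL(V)$ by $\bar\rho$ has the graph of $\rho_0$ as its identity component. Its group of components is a central extension:
\begin{equation}\label{eq:ext}
1\longrightarrow\mu_d\longrightarrow\widetilde\Gamma\longrightarrow\Gamma_{K_1}\longrightarrow1,
\end{equation}
whose splittings correspond to the lifts of $\bar\rho$ to $GL(V)_{\Qb}$.

For a finite place $v$ of $K_1$, let $\ell=2$ if $v\nmid2$, and $\ell=3$ otherwise. Fix embeddings of $\Qb$ into $\Qb_2$ and $\Qb_3$. The splittings of \eqref{eq:ext} over the decomposition group $\Gamma_v$ correspond to the lifts of the $\ell$-adic realization of $\bar\rho$ on $\Gamma_v$. This realization has unipotent inertia. It is therefore described by a nilpotent element, and a Frobenius element which scales it. Any lift of the Frobenius element defines a local splitting with unipotent inertia. We fix one for each $v$.

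The field $K_1$ is totally imaginary and contains $\mu_d$. So the class of \eqref{eq:ext} is an element of $\mathrm{Br}(K_1)[d]$ which is everywhere locally trivial, and \eqref{eq:ext} splits.

A global lift $\rho$ is defined over some number field $E'\supset E$. The underlying motive is a direct summand of $H^1$ of a Weil restriction of a power of $A$. So it is $H^1$ of an abelian variety $A_\rho$ over $K_1$, with an action of $E'$ up to isogeny.

\subsubsection{}
At each $v$, the global splitting differs from the local one by a character $\eta_v:\Gamma_v\to\mu_d$. By Kummer theory, $\eta_v$ is an element of $K_{1,v}^\times/K_{1,v}^{\times d}$, and it is represented by a unit for almost all $v$.

Let $\Sigma$ be a finite set of places of $K_1$ that generates the class group and contains the places dividing $d_0!$. After twisting $\rho$ by the Kummer character of an element of $K_1^\times$, we may assume that $\eta_v$ is unramified for all $v\notin\Sigma$. Let $K_2/K_1$ be a finite extension such that, for $v\in\Sigma$, every element of $K_{1,v}^\times$ is a $d_0!$-th power in each completion of $K_2$ above $v$. Then at every finite place of $K_2$, inertia acts unipotently on one of the components of $H^1(A_\rho,\Qb_\ell)$ under $E'$.

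It follows that $A_\rho$ is semistable over $K_2$. Indeed, inertia acts unipotently on a component of the Tate module if and only if its invariants there do not grow under finite extensions. These invariants form the Tate module of the special fiber of the N\'eron model \cite[IX]{SGA7}, which is rationally free over $E'\otimes\Q_\ell$. So the condition does not depend on the component.

\subsubsection{}
For $\tau\in\Gamma_E$, the conjugate ${}^\tau\!\rho$ is another lift of $\bar\rho$. Over $K_2$, it differs from $\rho$ by a character $\Gamma_{K_2}\to\mu_d$, which is unramified because both lifts have unipotent inertia.

Let $L$ be the Galois closure of the Hilbert class field of $K_2$. The restriction of $\rho$ to $\cG_L$ is then fixed by $\Gamma_E$, so it is defined over $E$. It is the $E$-motive $V_i=H^1(A_i)$ of a semistable abelian variety over $L$. Its determinant is $\delta$, and the action of $\fg_i$ on it is equivariant by construction. This completes the proof of Proposition \ref{prop:lift}. \qed

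\section{The variation of the height in an isogeny class}\label{sec:isog}

In this section we prove Proposition \ref{prop:isog}. We work over $L$, and put $g=[L:\Q]$. A prime $p$ is called \emph{large} if it is unramified in $L$ and exceeds $n(w+1)+2$, and \emph{small} otherwise. We write $O_p(1)$ for a bounded quantity that vanishes when $p$ is large.

\subsection{Frobenius eigenvalues}\label{ss:frob}

Apply Proposition \ref{prop:lift} with a field $E$ of bounded degree, for instance the compositum of $L$ and the splitting field of a maximal torus of $G$. The abelian variety $B$ of \eqref{eq:B} has bounded dimension.

Let $\ell\nmid N(M)$ be a prime. Let $W_\ell$ be the set consisting of $\ell$ and of the eigenvalues of the geometric Frobenius elements $\mathrm{Fr}_v$, for $v\mid\ell$, on $H^1(B)$. It is a $\Gamma_\Q$-stable set of Weil numbers, of bounded cardinality.

If $\lambda$ is a weight of a constituent $U$ of $M_B\otimes E$, then $(\dim U)\lambda-\det U$ is a sum of a bounded number of roots. Each root of $\fg_i$ is a difference of two weights of $V_i$, and $\det U\in\Delta$. Consequently, for $p\neq\ell$, the $n!$-th power of any eigenvalue $\alpha$ of $\mathrm{Fr}_v$ on $M_p$ is a monomial with bounded exponents in the elements of $W_\ell$. The number $\alpha$ is a Weil number of weight $w$.

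Given a bound on the exponents, let $R_\ell$ be the product of the numbers $\beta-1$, where $\beta$ ranges over the monomials within this bound whose absolute value is not $1$. It is a non-zero element of $\Z[1/\ell]$, and:
\begin{equation}\label{eq:R}
\sum_{p\neq\ell}v_p(R_\ell)\log p=O(\log\ell).
\end{equation}

\subsection{The contribution of one prime}

\subsubsection{}
The archimedean metrics do not depend on the lattice. So $\hK(M,T)-\hK(M,T')=\sum_p\delta_p$, where $\delta_p$ is the contribution of the places above $p$.

Choose a basis $(e_i)$ of $T_p$ such that $(p^{a_i}e_i)$ is a basis of $T'_p$, with $a_1\le\dots\le a_n$. For $v\mid p$, choose a homogeneous basis $(f_{i,v})$ of $\cH(T_p)$, of degrees $r_{i,v}$, such that $(b_{i,v}f_{i,v})$ is a basis of $\cH(T'_p)$, where $v_p(b_{i,v})$ is non-decreasing in $i$. Lemmas \ref{lem:HT} and \ref{lem:FL}(1) give $v_p(b_{i,v})=a_i+O_p(1)$.

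Put
$$m_j=a_{j+1}-a_j,\qquad d_{j,v}=r_{1,v}+\dots+r_{j,v},\qquad d_j=\sum_{v\mid p}[L_v:\Q_p]\,d_{j,v}.$$
By Hodge symmetry, $\sum_i(r_{i,v}-w/2)=0$. Summation by parts yields:
\begin{equation}\label{eq:abel}
\delta_p=\frac{\log p}{g}\sum_{v\mid p}[L_v:\Q_p]\sum_i\Big(r_{i,v}-\frac w2\Big)v_p(b_{i,v})
=-\log p\sum_{j=1}^{n-1}m_j\Big(\frac{d_j}g-\frac{jw}2\Big)+O_p(1).
\end{equation}
We shall prove that, for $\ell\nmid pN(M)$:
\begin{equation}\label{eq:claim}
d_j\neq gjw/2\quad\Longrightarrow\quad m_j=O(v_p(R_\ell))+O_p(1).
\end{equation}

\subsubsection{}
Fix $j$, and write $m=m_j$ and $\omega=e_1\wedge\dots\wedge e_j$. We may assume that $m>0$, and that $m$ exceeds any given bound if $p$ is small. The image of the stable lattice
$$T''=p^{-(a_1+\dots+a_j)}\textstyle\bigwedge^jT'_p$$
in $(\bigwedge^jT_p)/p^m$ is the line generated by $\omega$. So $\Gamma_L$ acts on this line by a character $\chi:\Gamma_L\to(\Z/p^m)^\times$.

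If $\gamma$ lies in an inertia group at a place not above $p$, it is unipotent on $\bigwedge^jT_p$, and $(\chi(\gamma)-1)^{2^n}=0$. So $\chi$ is unramified outside $p$ modulo $p^{m'}$, where $m'=\lceil m/2^n\rceil$. Let $\mathrm{Ver}:\Gamma_\Q^{\mathrm{ab}}\to\Gamma_L^{\mathrm{ab}}$ be the transfer, and define:
$$\psi=(\chi\circ\mathrm{Ver})\,\cyc^{d_j}:\Gamma_\Q\longrightarrow(\Z/p^{m'})^\times.$$
This character factors through $\Gal(\Q(\mu_{p^\infty})/\Q)$. We claim that it has bounded order, after decreasing $m'$ by $O_p(1)$.

Suppose that $p$ is large. By Lemma \ref{lem:FL}(1), the functor $\cH$ maps the line generated by $\omega$ to the line generated by $f_{1,v}\wedge\dots\wedge f_{j,v}$. By Lemma \ref{lem:FL}(2), $\chi\cyc^{d_{j,v}}$ is unramified at $v$. So $\psi$ is unramified at $p$, hence trivial.

Suppose that $p$ is small. Put $z_v=\theta(f_{1,v})\wedge\dots\wedge\theta(f_{j,v})$. By Lemma \ref{lem:HT}, this vector has norm $p^{O(1)}$ with respect to $\bigwedge^jT_p$, and it lies in $p^{-c}T''\otimes\cO_{\C_p}$ for a bounded $c$. Therefore $z_v\equiv y_v^{-1}\omega$ modulo $p^{m-c}$, for some $y_v\in\C_p^\times$ of bounded valuation. The decomposition group acts on $z_v$ by $\cyc^{-d_{j,v}}$. After increasing $c$, we get:
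$$\gamma(y_v)/y_v\equiv\chi(\gamma)\cyc(\gamma)^{d_{j,v}}\pmod{p^{m-c}}\qquad(\gamma\in\Gamma_{L_v}).$$
Let $y=\prod_{v\mid p}\prod_\tau\tau(y_v)$, where $\tau$ runs through representatives of $\Gamma_{\Q_p}/\Gamma_{L_v}$. By the definition of the transfer, $\gamma(y)/y\equiv\psi(\gamma)$ modulo $p^{m'-c}$ for $\gamma\in\Gamma_{\Q_p}$. Lemma \ref{lem:char} proves the claim.

\subsubsection{}
Let $e$ be a bounded multiple of $n!$ with $\psi^e=1$. Let $e_v$ be the ramification index of $v\mid\ell$, and consider the automorphism
$$\Phi=\ell^{-d_j}\bigotimes_{v\mid\ell}\textstyle\bigwedge^j\mathrm{Fr}_v^{e_v}\qquad\text{of}\qquad\displaystyle\bigotimes_{v\mid\ell}\textstyle\bigwedge^jT_p.$$
Modulo $p^{m'}$, it multiplies the primitive vector $\bigotimes_v\omega$ by $\psi(\mathrm{Fr}_\ell)$. Hence $p^{m'}$ divides $\det(\Phi^e-1)$.

By \ref{ss:frob}, the eigenvalues of $\Phi^e$ are monomials with bounded exponents in the elements of $W_\ell$, and we use this bound to define $R_\ell$. Their absolute value is $\ell^{e(gjw/2-d_j)}$. If it is not $1$, then $\det(\Phi^e-1)$ divides a bounded power of $R_\ell$ in $\Z_p$. This proves \eqref{eq:claim}.

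\subsection{Conclusion}

Let $\ell$ and $\ell'$ be the two smallest primes that do not divide $N(M)$. They are $O(\log(3N(M)))$, by Chebyshev's estimate. Apply \eqref{eq:claim} with $\ell$ when $p\neq\ell$, and with $\ell'$ when $p=\ell$. Then \eqref{eq:abel} and \eqref{eq:R} give $\sum_p|\delta_p|=O(\log(\ell\ell'))$. \qed

\section{Heights and Dynkin indices}\label{sec:dynkin}

In this last section we prove Proposition \ref{prop:dynkin}. The letter $X$ denotes one of the $E$-motives $U$ or $V_i$. It is an absolutely irreducible $\fg$-module. Its \emph{structure tensors} are the brackets of the $\fg_i$, the tensors inverse to their Killing forms, and the actions $\fg_i\otimes X\to X$. They are morphisms of $E$-motives.

\subsection{Choice of the coefficients and of the lattices}

We first recall an observation of Serre and Larsen (see \cite[Lemma 2.4]{Lar95}). Over an extension of $\Q_p$ of bounded degree, $G^\ad$ splits. The image of $\Gamma_L$ is compact, so it fixes the barycenter of a facet of the Bruhat--Tits building. This point has coordinates with bounded denominators, so it becomes hyperspecial over a further extension of bounded degree. Thus there are a field $E^{(p)}$, of bounded degree over $\Q_p$, and a reductive model of $G^\ad$ over its ring of integers, whose integral points contain the image of $\Gamma_L$.

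For all but finitely many $p$, we take $E^{(p)}=\Q_p$, and the model deduced from a fixed lattice of $M$. By weak approximation and Krasner's lemma, there is a number field of bounded degree whose completions above each $p$ contain $E^{(p)}$. Let $E$ be its compositum with $L$ and with a splitting field of $G$ of bounded degree.

The Lie algebras of the simply connected covers of these models define $\cO_E$-lattices $\mathfrak l_i$ of the motives $\fg_i$. They are closed under the bracket. The discriminant of their Killing form is that of a Chevalley lattice, so it is generated by a bounded integer.

Locally, $\mathfrak l=\bigoplus_i\mathfrak l_i$ preserves a lattice in every $\fg$-module. So the $\mathfrak l$-module generated by any $\cO_E$-lattice of the motive $X$ is again a lattice of $X$. We call it $T_X$. For these lattices, the structure tensors have bounded denominators.

\subsection{Hermitian vector bundles over $\cO_E$}

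\subsubsection{}
Let $P$ be a semistable $E$-motive over $L$, of weight $w_P$ and bounded rank, with an $\cO_E$-lattice. Since $L$ is Galois and contained in $E$, we have:
$$\gr P_\dR=\bigoplus_{\sigma\in\Gal(L/\Q)}P_\sigma,$$
where $P_\sigma=\bigoplus_rP^r_\sigma$ is the graded $E$-vector space on which $L$ acts through $\sigma$. We equip $P_\sigma^r$ with the projection of the Hodge lattice $\cH^r$. The direct sum of these projections contains $\cH^r$, with an index dividing a bounded power of the discriminant of $L$.

Fix an embedding $\iota:L\to\C$ for each archimedean place of $L$. The pairs $(\iota,\tau)$, with $\tau:E\to\C$, index the archimedean places of $E\otimes L=\prod_\sigma E$. Complex conjugation on the Betti realization at $\iota$ exchanges the components $(\iota,\tau)$ and $(\iota,\bar\tau)$, which are distinct. We choose Hermitian metrics on the graded pieces of one component in each such pair, and transport them to the other. These metrics may be used to compute the height of $P$, and they make $P^r_\sigma$ a Hermitian vector bundle over $\cO_E$.

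Its Arakelov degrees over $\cO_E$ and over $\cO_L$ differ by $\frac12\dim_EP_\sigma^r$ times the logarithm of the norm of the discriminant of $E/L$. This discriminant is not bounded. However it disappears from the height, because $\sum_{\sigma,r}(r-w_P/2)\dim_EP_\sigma^r=0$ by Hodge symmetry. So, with degrees taken over $\cO_E$:
\begin{equation}\label{eq:hE}
\hK(P)=\frac1{[L:\Q]}\sum_\sigma\sum_r\Big(r-\frac{w_P}2\Big)\dega P_\sigma^r+O(1).
\end{equation}

\subsubsection{}
We apply this to $\fg_i$, $X$ and $\det_EX$. The graded Lie algebra $\fg_\sigma$ and its graded modules $X_\sigma$ are forms of $\fg$ and of the $X$. Over $\C$, there are only finitely many isomorphism classes of such graded systems, with our bounds on dimensions and degrees. We fix metrics on one representative of each class, and choose the archimedean metrics by transport from it. We give $(\det_EX)_\sigma$ the determinant metric.

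Now enlarge the set of small primes by all primes below a suitable bound. The following property holds.

\smallskip
$(*)$ \emph{At every place of $E$, the structure tensors of $(\fg_\sigma,X_\sigma)$ have bounded norm, and so do the isomorphism $\bigotimes_r\det X_\sigma^r\simeq(\det_EX)_\sigma$ and its inverse. Above large primes, these norms are at most $1$.}
\smallskip

At archimedean places, this holds by construction. Above a small prime, Lemma \ref{lem:HT} compares the Hodge lattices with $\mathfrak l_i\otimes\cO_{\C_p}$, $T_X\otimes\cO_{\C_p}$ and $\det T_X\otimes\cO_{\C_p}$, compatibly with the action of $\cO_E$ and with tensor products. Above a large prime, $\cH$ is exact and commutes with tensor products by Lemma \ref{lem:FL}(1), applied after Tate twists. It therefore also commutes with tensor products and exterior powers over $\cO_E$.

\subsection{An arithmetic proportionality}

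For a graded Hermitian vector bundle $Y=\bigoplus_rY^r$ over $\cO_E$, let $\bar r(Y)$ be the average of its degrees, and put:
$$\nu(Y)=\sum_r\big(r-\bar r(Y)\big)\,\dega Y^r.$$

\begin{lemma}\label{lem:nu}
We have $\nu(X_\sigma)=\sum_i\kappa_i(X)\,\nu(\fg_{i,\sigma})+O(1)$.
\end{lemma}

\begin{proof}
Fix the dimensions of all the graded pieces; there are finitely many possibilities. Let $\mathcal X$ be the affine $\Qb$-variety that parametrizes the graded Lie brackets on the spaces $\fg_{i,\sigma}$, together with inverses of their Killing forms and a graded action of their sum on $X_\sigma$. The group
$$\mathbf H=\prod_{i,r}GL(\fg_{i,\sigma}^r)\times\prod_rGL(X_\sigma^r)$$
acts on it. By Whitehead's lemmas, $H^2(\mathfrak s,\mathfrak s)=H^1(\mathfrak s,\End\,Y)=0$ for every semisimple Lie algebra $\mathfrak s$ and every module $Y$. The parts of degree zero of these groups vanish as well. So every orbit in $\mathcal X$ is open. Hence the orbits are finite in number, and closed.

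Let $\mathcal Y$ be the orbit of $(\fg_\sigma,X_\sigma)$. Consider the character of $\mathbf H$, with rational exponents:
$$\phi=\prod_r(\det\nolimits_{X_\sigma^r})^{r-\bar r(X_\sigma)}\cdot\prod_{i,r}(\det\nolimits_{\fg_{i,\sigma}^r})^{-\kappa_i(X)\,r}.$$
The grading of $\fg_\sigma$ is a derivation, so it is $\ad(y)$ for some $y\in\fg_\sigma^0$. In particular $\bar r(\fg_{i,\sigma})=0$. By Schur's lemma, and because $y$ has trace zero, $y$ acts on $X_\sigma^r$ by $r-\bar r(X_\sigma)$. The Lie algebra of the stabilizer consists of the pairs $(\ad\,x,\,x+t)$, with $x\in\fg_\sigma^0$ and $t$ a scalar. On such a pair, the differential of $\phi$ takes the value:
$$\mathrm{tr}_{X_\sigma}\big(y(x+t)\big)-\sum_i\kappa_i(X)\,\mathrm{tr}_{\fg_{i,\sigma}}(\ad\,y\circ\ad\,x)=0.$$
So some power $\phi^a$, with $a\geq1$, is a character which is trivial on the stabilizer. It defines an invertible regular function $f$ on $\mathcal Y$, with $f(hz)=\phi^a(h)f(z)$. Since $\mathcal Y$ is closed, $f$ and $f^{-1}$ are polynomials in the structure constants, with algebraic coefficients. Only finitely many pairs $(\mathcal Y,f)$ are needed.

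Let $z\in\mathcal Y$ be the point defined by $E$-bases of the graded pieces. Take a number field that contains $E$ and the coefficients of $f^{\pm1}$. At each of its places $v$, let $h_v\in\mathbf H$ be the change to orthonormal bases. By $(*)$, the number $\log|f(h_vz)|_v$ is bounded, and vanishes above all primes that exceed some bound. Summing over $v$ with the usual normalization, and applying the product formula to $f(z)$, we find that $\sum_v\log|\phi^a(h_v)|_v$ is bounded. Up to sign, this sum is
$$\frac a{[E:\Q]}\Big(\nu(X_\sigma)-\sum_i\kappa_i(X)\,\nu(\fg_{i,\sigma})\Big).\qedhere$$
\end{proof}

\subsection{End of the proof of Proposition \ref{prop:dynkin}}

Let $u$ be the rank of $X$ over $E$. By \eqref{eq:hE} for $X$ and for $\det_EX$, and by $(*)$:
$$\hK(X,T_X)=\frac1{[L:\Q]}\sum_\sigma\nu(X_\sigma)+\frac1u\,\hK(\det\nolimits_EX,\det T_X)+O(1).$$

The second term is bounded. Indeed, by Proposition \ref{prop:lift}(3), $\det_EX$ is isomorphic as an $L$-motive to a sum of $[E:L]$ copies of some $\delta\in\Delta$. Every $L$-linear automorphism of its Betti realization is an automorphism of the motive. So this integral motive is determined by $\delta$ and by the isomorphism class of the projective $\cO_L$-module $\det T_X$, which has bounded rank. It thus belongs to a fixed finite set.

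Put $x_i=[L:\Q]^{-1}\sum_\sigma\nu(\fg_{i,\sigma})$. Lemma \ref{lem:nu} now gives:
$$\hK(U,T_U)=\sum_i\kappa_i(U)\,x_i+O(1)\qquad\text{and}\qquad\hK(V_i,T_{V_i})=\kappa_i(V_i)\,x_i+O(1).$$
Eliminating the $x_i$ proves Proposition \ref{prop:dynkin}. \qed

\end{document}
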